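\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[A differential equation for cubic threefolds]{Intermediate Jacobians of cubic threefolds via a differential equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Shiota, conjectured by Novikov, Jacobians of curves are characterized by the KP equation. We prove a result of the same kind for intermediate Jacobians of cubic threefolds. Their theta functions satisfy a system of conservation laws with constant coefficients, and this system characterizes them among the principally polarized abelian varieties of dimension at least five whose theta divisor has isolated singularities. The conserved tensor is built from the Weierstrass functions of the plane sections of the cubic.
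\end{abstract}
\maketitle

\section{Introduction}
Since the work of Clemens and Griffiths \cite{cg}, the intermediate Jacobians of cubic threefolds have been studied side by side with the Jacobians of curves. In both cases one faces a Schottky problem: to recognize them among all principally polarized abelian varieties (ppavs). For curves, one approach goes back to Andreotti and Mayer \cite{am} and uses the singularities of the theta divisor. Another uses equations satisfied by the theta function. It led to Shiota's proof of the Novikov conjecture \cite{shiota}, to Krichever's proof of the trisecant conjecture \cite{kri}, and to the characterization of Prym varieties by Grushevsky and Krichever \cite{gk}.

For cubic threefolds the first approach is well developed. Casalaina-Martin and Friedman \cite{cmf,casa} showed that the locus $I\subset\calA_5$ of intermediate Jacobians is detected by a triple point of the theta divisor. Its closure $\bar I$ was described by Casalaina-Martin and Laza \cite{cml}, and its class was computed by Grushevsky and Hulek \cite{gh}. As far as we know, the second approach has had no counterpart: no differential equation has been proposed that would do for cubic threefolds what the KP equation does for curves. The purpose of this paper is to give such an equation.

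To write it down, let $\theta$ be the theta function of a ppav $(A,\Theta)$ of dimension $g$, put $u=\log\theta$, and denote derivatives by subscripts. We consider the system
\begin{equation}\label{pde}
\begin{gathered}
\sum_{j=1}^g\frac{\partial G^{ij}}{\partial z_j}=0\qquad(1\le i\le g),\\
G^{ij}=\sum_{k,l,m,n} a^{ij}_{klmn}\,(u_{klmn}+6u_{kl}u_{mn})+\sum_{k,l} c^{ij}_{kl}\,u_{kl}.
\end{gathered}
\end{equation}
Here $a$ and $c$ are constants, symmetric in the upper indices and in the lower indices. Some vector fields have divergence zero whatever the function $u$ is, namely those with components
\begin{equation}\label{triv}
e^j+\sum_{k,l}e^{jk}_{l}\,u_{kl},\qquad\text{where } e^j \text{ and } e^{jk}_l=-e^{kj}_l \text{ are constants}.
\end{equation}
We call these \emph{trivial}. We call the matrix $G$ \emph{nontrivial} if one of its rows is not trivial, and \emph{nondegenerate} if $\sum_iy_iG^{i\bullet}$ is not trivial for any $y\ne0$ in $\bC^g$.

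\begin{teo}\label{main1}
Let $(A,\Theta)$ be a ppav of dimension $g\ge5$ whose theta divisor has at most isolated singularities. Then $(A,\Theta)$ is the intermediate Jacobian of a smooth cubic threefold if and only if $\theta$ satisfies a system \eqref{pde} with $G$ nondegenerate. When $g=5$, it is enough that $G$ be nontrivial.
\end{teo}

In particular, the equation forces the dimension to be five and the theta divisor to be singular. Note also that the unknown constants enter \eqref{pde} linearly, which is not the case for the KP equation.

The tensor $G$ has a simple meaning in terms of the cubic $X=\{f=0\}$. Recall that a general point $z$ of $\Theta$ is the difference of two skew lines $\ell,\ell'\subset X$, and that the hyperplane they span has equation $d\theta(z)=0$. A general linear form $y$ cuts a plane in this hyperplane. That plane meets $X$ in an elliptic curve $E$, which carries the two points $p=\ell\cap E$, $p'=\ell'\cap E$ and the holomorphic form
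$$
\omega_E=\operatorname{Res}\frac{\sum_i(-1)^iz_i\,dz_1\cdots\widehat{dz_i}\cdots dz_5}{f\cdot d\theta(z)\cdot y}.
$$
Let $\wp$ be the Weierstrass function of the period lattice of $\omega_E$.

\begin{teo}\label{main2}
On the intermediate Jacobian of a smooth cubic threefold, the nontrivial tensor $G$ satisfying \eqref{pde} is unique up to a scalar and up to tensors with trivial rows. It can be scaled so that the second order theta functions $S^{ij}=\theta^2G^{ij}$ satisfy, for general $z\in\Theta$ and general $y$,
\begin{equation}\label{wp}
\sum_{i,j}S^{ij}(z)\,y_iy_j=\wp\left(\int_{p'}^{p}\omega_E\right).
\end{equation}
\end{teo}

The hypothesis on the singularities can be traded for an initial condition. One then obtains the closure of the intermediate Jacobian locus.

\begin{teo}\label{main3}
An indecomposable ppav of dimension $g\ge4$ belongs to $\bar I$ if and only if $\theta$ satisfies a system \eqref{pde} with $\theta^2G^{ij}=z_iz_j+O(|z|^3)$ in linear coordinates centered at some point.
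\end{teo}

The proofs rest on the observation that a row of $\theta^2G$ is a vector field tangent to $\Theta$, and that it is trivial when it is locally a Koszul relation among the derivatives of $\theta$ (Section \ref{seccur}). For smooth $\Theta$ such Koszul complexes were used by Cho and Nakayashiki \cite{cn} to study the differential structure of abelian functions. In Section \ref{seccub} we take \eqref{wp} as a definition, and check that it produces second order theta functions. The geometry needed there, that of double-sixes on hyperplane sections, comes from \cite{cg}; see also Kanev \cite{kanev}.

For the converse (Section \ref{secconv}), we show that a conservation law gives an eigenvector of eigenvalue $2$ in the Brieskorn lattice of a singular point. As in mechanics, the symmetry of $G$ yields further conservation laws, those of angular momentum, and these exclude every singular point of minimal exponent at least $2$. The remaining points are controlled by a vanishing theorem and an argument of Musta\c t\u a and Popa \cite{mp}. We arrive at a point of multiplicity $(g+1)/2$, and conclude with the theorem of \cite{cmf,casa}. Theorem \ref{main3} is proved in Section \ref{secclos}.

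We should be clear about the limits of these results. We do not classify the solutions of \eqref{pde} when $\Theta$ has non-isolated singularities and no initial condition is imposed, and we do not know a Lax pair for the system. The triple point criterion is used, not reproved. Nor do we settle the conjecture, discussed by Meng and Popa \cite{mengp}, on the irreducible theta divisors with a point of multiplicity $(g+1)/2$.

\subsection{Notations and Conventions}
The ground field is $\bC$. We write $A=T/\Lambda$, with linear coordinates $z_1,\dots,z_g$ on $T$ and $\omega=dz_1\wedge\dots\wedge dz_g$. The divisor $\Theta$ is symmetric, and $\theta$ is even or odd. Sections of $\calO_A(k\Theta)$ are regarded as functions on $T$. All sections of $\calO_A(2\Theta)$ are even. For a function or a vector field, \emph{order} means order of vanishing at the origin.

We let $\calH_k\subset H^0(A,2\Theta)$ be the span of the Hirota derivatives
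$$
P(\partial_w)\,\theta(z+w)\theta(z-w)\big|_{w=0},\qquad \deg P\le k .
$$
Thus $\calH_2$ is spanned by $\theta^2$ and the $\theta^2u_{kl}=\theta\theta_{kl}-\theta_k\theta_l$. Up to multiples of $\theta^2$, the elements of $\calH_4$ are the functions $\theta^2G^{ij}$ allowed in \eqref{pde}. If $(A,\Theta)$ is indecomposable, the Gauss map of $\Theta$ is dominant. Looking at polar parts, one sees that the $u_{kl}$ are then linearly independent modulo constants, and that the $u_{jkl}$ are linearly independent.

\section{Conservation laws on abelian varieties}\label{seccur}
\subsection{Currents and stress tensors}
It is convenient to allow arbitrary second order theta functions in place of the elements of $\calH_4$.

\begin{dfn}
A \emph{current} is a vector field $\xi=\sum_j\xi_j\,\partial/\partial z_j$ with components $\xi_j\in H^0(A,2\Theta)$ such that $\dv(\xi/\theta^2)=0$. It is \emph{trivial} if $\xi/\theta^2$ has the form \eqref{triv}. A \emph{stress tensor} is a symmetric matrix $S=(S^{ij})$ whose rows $\xi^i=\sum_jS^{ij}\partial/\partial z_j$ are currents. We call $S$ nontrivial or nondegenerate when $S/\theta^2$ is.
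\end{dfn}

So the solutions of \eqref{pde} correspond to the stress tensors with entries in $\calH_4$. The equation for a current can be written as
\begin{equation}\label{cof}
\xi(\theta)=b\,\theta,\qquad b=\tfrac12\dv\xi .
\end{equation}
We call $b$ the \emph{cofactor} of $\xi$, and write $b^i$ for the cofactor of the row $\xi^i$. By \eqref{cof} the local flow of $\xi$ preserves $\Theta$, so $\xi$ vanishes at the isolated singular points of $\Theta$.

\begin{lem}\label{lemtan}
Let $\xi$ be a vector field with components in $H^0(A,2\Theta)$.
\begin{itemize}
\item[i)] If $\xi(\theta)$ vanishes on $\Theta$, then $\xi$ is a current.
\item[ii)] If $(A,\Theta)$ is indecomposable and $\xi$ is a current with components in $\calH_2$, then $\xi$ is trivial.
\end{itemize}
\end{lem}
\begin{proof}
In case i), $\dv(\xi/\theta^2)=(\theta\dv\xi-2\xi(\theta))/\theta^3$ is a function on $A$ with at most a double pole along $\Theta$, so it is even. It is also odd, being a sum of derivatives of even functions. Hence it is zero.

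In case ii), write $\xi_j/\theta^2=e^j+\sum e^j_{kl}u_{kl}$. Since the $u_{jkl}$ are independent, the tensor $(e^j_{kl})$ lies in the kernel of $T\otimes\Sym^2T\to\Sym^3T$. This kernel is the image of $\Lambda^2T\otimes T$.
\end{proof}

\subsection{A local criterion for triviality}
At a singular point $x$ of $\Theta$, lifted to $T$, let $\Jac=(\theta_1,\dots,\theta_g)\subset\calO_{T,x}$. If $x$ is isolated, the $\theta_j$ form a regular sequence. Any germ of vector field that kills $\theta$ is then a \emph{Koszul field}, that is, of the form $\sum_{j,k}A^{jk}\theta_k\,\partial/\partial z_j$ with $(A^{jk})$ holomorphic and skew.

\begin{pro}\label{proloc}
Assume that $g\ge5$ and that $\Theta$ has at most isolated singularities. A current whose cofactor lies in $\Jac$ at every singular point is trivial.
\end{pro}
\begin{proof}
Put $K_p=\Lambda^pT\otimes\calO_\Theta((3-p)\Theta)$. Contraction with $d\theta$ makes $K_\bullet$ a complex, exact on the smooth locus of $\Theta$. At a singular point its homology is $\mathrm{Tor}_p(\calO/\Jac,\calO_\Theta)$, which vanishes for $p\ge2$. If $B_p$ is the image of $K_p\to K_{p-1}$, we thus have exact sequences
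$$
0\to B_{p+1}\to K_p\to B_p\to0\qquad(p\ge2).
$$
Let $\xi$ be the current. At a singular point write $b=\zeta(\theta)$ for a local vector field $\zeta$. Then $\xi-\theta\zeta$ kills $\theta$, so it is a Koszul field. Hence $\xi|_\Theta$ is a section of $B_2$.

We claim that $H^0(K_2)\to H^0(B_2)$ is onto. For $4\le p\le g$ we have $H^{p-2}(K_p)=0$, since $H^i(\calO_\Theta(-k\Theta))=0$ for $k>0$ and $i\le g-2$. It follows that $H^2(B_4)=0$, so $H^1(K_3)\to H^1(B_3)$ is onto. It therefore suffices to show that $H^1(K_3)\to H^1(K_2)$ is injective.

We have $H^1(\calO_\Theta)=H^1(\calO_A)$, and the coboundary identifies $H^i(\calO_\Theta(\Theta))$ with $H^{i+1}(\calO_A)$. For $i=0$ this gives the isomorphism $T\cong H^1(\calO_A)$ that sends $v$ to the class of $\partial_v\theta$. Our map becomes
$$
T\otimes\Lambda^3T\to\Lambda^2T\otimes\Lambda^2T,\qquad
e\otimes v_1\wedge v_2\wedge v_3\mapsto\sum_{\text{cyclic}}(e\wedge v_1)\otimes(v_2\wedge v_3).
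$$
Up to sign, this is the raising operator of $\mathfrak{sl}_2$ on $\Lambda^4(T\otimes\bC^2)$ from weight $-2$ to weight $0$. It is injective, and the claim follows.

Since the $\theta_l$ span $H^0(\calO_\Theta(\Theta))$, the claim says that $\xi$ agrees on $\Theta$ with a trivial current. The components of the difference lie in $\theta\cdot H^0(A,\Theta)=\bC\theta^2$.
\end{proof}

\section{Cubic threefolds and their plane sections}\label{seccub}
In this section $(A,\Theta)$ is the intermediate Jacobian of a smooth cubic threefold $X$, and $F$ is the Fano surface of lines on $X$. We need the following facts.

\begin{teo}[\cite{cg,btheta}]\label{teocg}
One can identify $\bP^4$ with $\bP(T)$ in such a way that:
\begin{itemize}
\item[i)] the Abel--Jacobi map embeds $F$ in $A$, and the tangent plane to $F$ at $\ell$ is the cone over the line $\ell$;
\item[ii)] the difference map $\delta:F\times F\to A$ has image $\Theta$ and degree $6$;
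\item[iii)] the origin is the only singular point of $\Theta$, and the leading term of $\theta$ there is an equation $f$ of $X$.
\end{itemize}
\end{teo}

\subsection{Plane cubics with two marked points}
The right hand side of \eqref{wp} turns out to be a polynomial in the coefficients of the plane cubic.

\begin{lem}\label{lemwp}
Let $E$ be a smooth cubic through $p=(1:0:0)$ and $p'=(0:1:0)$, with affine equation
$$
\varphi=a_1s^2t+a_2st^2+b_1s^2+b_0st+b_2t^2+c_1s+c_2t+c_0=0,
$$
and let $\omega_E=ds/\varphi_t$. Then
$$
\wp\Big(\int_{p'}^p\omega_E\Big)=\frac1{12}\left(b_0^2+8b_1b_2-4a_1c_2-4a_2c_1\right).
$$
\end{lem}
\begin{proof}
By continuity we may take the coefficients to be general. Put $B=a_1s^2+b_0s+c_2$. On $E$ the function $w=\varphi_t$ satisfies
$$
w^2=q(s):=B^2-4(a_2s+b_2)(b_1s^2+c_1s+c_0).
$$
At $p$ we have $s=\infty$ and $w/s^2=a_1$. At $p'$ we have $s=s_0:=-b_2/a_2$ and $w=w_0:=-B(s_0)$. A formula of Weierstrass \cite[\S20.6]{ww} reads
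$$
\wp\Big(\int_{(s_0,w_0)}^{(s,w)}\frac{ds}w\Big)=\frac{ww_0+q(s_0)}{2(s-s_0)^2}+\frac{q'(s_0)}{4(s-s_0)}+\frac{q''(s_0)}{24}.
$$
Its value at $p$ is $-a_1B(s_0)/2+q''(s_0)/24$. Using $B'^2=4a_1B+b_0^2-4a_1c_2$, one finds
$$
q''(s_0)=12a_1B(s_0)+2(b_0^2-4a_1c_2)+16b_1b_2-8a_2c_1,
$$
and the lemma follows.
\end{proof}

\subsection{Construction of the stress tensor}
Let $U\subset F\times F$ be the set of pairs of skew lines. By Theorem \ref{teocg}, $\delta$ is an \'etale map from $U$ to the smooth locus of $\Theta$, and the tangent hyperplane to $\Theta$ at $\delta(\ell,\ell')$ is the span of $\ell$ and $\ell'$.

\begin{lem}\label{lemcodim}
The complement of $\delta(U)$ has codimension at least two in $\Theta$.
\end{lem}
\begin{proof}
The diagonal is contracted, so it suffices to treat a general member $(\ell_1,\ell_2)$ of a three-dimensional family of pairs of distinct incident lines. Only finitely many points of $X$ lie on infinitely many lines, and the lines through such a point form a curve. Hence $x=\ell_1\cap\ell_2$ is a general point of $X$.

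The tangent hyperplane section at $x$ is then a cubic surface whose only singularity is a node at $x$, and six distinct lines pass through $x$. Let $\ell_3$ be a third such line. For $i=1,2$, let $\ell_{i3}$ be the residual line in the plane $\langle\ell_i,\ell_3\rangle$. Since $x$ is a node, these two planes are distinct and $\ell_{i3}$ does not contain $x$. A common point of $\ell_{13}$ and $\ell_{23}$ would lie on three non-coplanar lines of the surface, and so would be a second singular point. Thus $(\ell_{23},\ell_{13})\in U$. Finally $\delta(\ell_1,\ell_2)=\delta(\ell_{23},\ell_{13})$, because all plane sections are rationally equivalent.
\end{proof}

\begin{pro}\label{proex}
There is a nontrivial stress tensor $S$ satisfying \eqref{wp}.
\end{pro}
\begin{proof}
Let $(\ell,\ell')\in U$, let $z\in T$ lift $\delta(\ell,\ell')$, and put $H=\ker d\theta(z)$. Let $y\in H^*$ be a linear form that vanishes identically on neither line. Its kernel $W\subset H$ carries the volume form $v$ defined by $d\theta(z)\wedge y\wedge v=\omega$. Locally in all the parameters we can choose a holomorphic basis $e_1,e_2,e_3$ of $W$, of volume one, with $[e_1]\in\ell$ and $[e_2]\in\ell'$.

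By Lemma \ref{lemwp}, the right hand side of \eqref{wp} extends to a holomorphic function of all these parameters, whether or not the plane section is smooth. The excluded forms $y$ have codimension two in $H^*$, so the function extends to every $y$. Multiplying $\omega_E$ by a constant $\lambda$ multiplies the right hand side of \eqref{wp} by $\lambda^{-2}$. Our function is therefore homogeneous of degree two in $y$, and also in $d\theta(z)$. In other words, it is a holomorphic section over $U$ of
$$
\delta^*\big(\Sym^2T_\Theta\otimes\calO_\Theta(2\Theta)\big).
$$

For a general pair the surface $X\cap\bP(H)$ is smooth, and the section depends only on the class of $\ell-\ell'$ in its Picard group. The six pairs of a double-six have the same class. They have the same image under $\delta$, and so make up a whole general fiber. Hence the section descends to $\delta(U)$.

As $\Theta$ is normal, Lemma \ref{lemcodim} shows that it extends to a section of $\Sym^2T\otimes\calO_\Theta(2\Theta)$ on $\Theta$. Since $H^1(A,\Theta)=0$, it lifts to a symmetric matrix $S$ of second order theta functions. By construction $\sum_jS^{ij}\theta_j$ vanishes on $\Theta$, so $S$ is a stress tensor by Lemma \ref{lemtan}.

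Suppose that all rows of $S$ were trivial. Then $S|_\Theta$ would be a quadratic polynomial in $d\theta$. For fixed general $H$ and $y$, and a fixed form on $E$, the number $\wp(\int_{p'}^p)$ would not depend on the skew lines $\ell,\ell'\subset X\cap\bP(H)$. Fix $\ell$, and let $\ell'$ run through three lines which are skew to $\ell$ and to each other. We get three distinct points of the Jacobian of $E$ with the same value of $\wp$. This is impossible.
\end{proof}

\subsection{Expansion at the triple point}
We now bring $S$ to the form \eqref{pde}. The next lemma is stated so as to apply in Section \ref{secclos} as well.

\begin{lem}\label{lemhir}
Let $(A,\Theta)$ be any indecomposable ppav of dimension five such that $\theta$ has order three, with leading term $f$.
\begin{itemize}
\item[i)] Every even $2$-jet at the origin is the jet of a section of $2\Theta$, and the sections of order at least four are exactly the elements of $\calH_2$.
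\item[ii)] If no nonzero quadratic form vanishes on $\{df(z):f(z)=0\}$, then every section of $2\Theta$ vanishing at the origin lies in $\calH_4$.
\end{itemize}
\end{lem}
\begin{proof}
On an indecomposable ppav, the sections of order at least four have codimension $1+g(g+1)/2$ in $H^0(A,2\Theta)$ \cite{gg}. Here they form a space of dimension $32-16=16$. It contains $\calH_2$, which also has dimension $16$. This proves i).

Let $B_{r,s}(z,w)$ be the part of bidegree $(r,s)$ of $f(z+w)f(z-w)$. If $P$ is a quartic form, the corresponding Hirota derivative of $\theta$ has $2$-jet $P(\partial_w)B_{2,4}$. By i), it suffices to show that the tensor $B_{2,4}$ has rank $15$. Exchanging $z$ and $w$, we may consider $B_{4,2}$ instead. For a quadratic form $P$ we have $P(\partial_w)B_{4,2}\equiv-2P(df)$ modulo $f$, and by hypothesis this is nonzero when $P\neq0$.
\end{proof}

\begin{pro}\label{projet}
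On the intermediate Jacobian of $X$, every stress tensor has entries in $\calH_4$ and satisfies $S^{ij}=c\,z_iz_j+O(|z|^4)$ for a constant $c$. If $c=0$ all its rows are trivial. If $c\ne0$ it is nondegenerate.
\end{pro}
\begin{proof}
The entries of $S$ vanish at the isolated singular point $0$. They lie in $\calH_4$ by Lemma \ref{lemhir}, since the dual variety of $X$ is a hypersurface of degree $24$.

Let $Q^{ij}$ be the quadratic part of $S^{ij}$. Define an endomorphism $\kappa$ of $T^*$ by letting $3\kappa(z_i)$ be the linear part of $b^i$. The quartic terms of \eqref{cof} and Euler's formula give $\sum_j(Q^{ij}-\kappa(z_i)z_j)f_j=0$. As the $f_j$ form a regular sequence,
$$
Q^{ij}=\kappa(z_i)z_j+\sum_kA^{ijk}f_k
$$
for constants $A^{ijk}$ that are skew in $j,k$.

Let $N$ be the span of the $f_k$. Two independent elements of $N$ have no common factor. The symmetry of $Q$ gives $y\kappa(y')-y'\kappa(y)\in N$ for all $y,y'\in T^*$. Let $c$ be an eigenvalue of $\kappa$. Taking $y$ to be an eigenvector, we find
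$$
\ker(\kappa-c)\cdot\operatorname{im}(\kappa-c)\subset N .
$$
If $\kappa\ne c$, both spaces on the left are nonzero and one of them has dimension at least two, a contradiction. So $\kappa=c$. Then $A^{ijk}$ is symmetric in $i,j$ and skew in $j,k$, hence zero.

The last two assertions follow from Lemma \ref{lemhir} i) and Lemma \ref{lemtan} ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
This follows from Propositions \ref{proex} and \ref{projet}.
\end{proof}

\begin{rem}
The proofs show how to read off the top coefficients of \eqref{pde} from the cubic. For $a^{ij}$ one may take the coefficients of any quartic form $P^{ij}$ such that $P^{ij}(\partial_w)f(z+w)f(z-w)|_{w=0}=z_iz_j$.
\end{rem}

\section{The singularities forced by a stress tensor}\label{secconv}
Throughout this section $g\ge5$ and $\Theta$ has at most isolated singularities. In particular $(A,\Theta)$ is indecomposable.

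\subsection{Currents and the Brieskorn lattice}
Let $x$ be a singular point of $\Theta$, with local ring $(\calO,\fm)$ in $T$. We recall some standard facts (see \cite{ss,jksy}). The Brieskorn lattice $H''=\Omega^g_x/d\theta\wedge d\Omega_x^{g-2}$ is contained in the Gauss--Manin system $\calG$. The operator $t$ is multiplication by $\theta$, and $\partial_t[d\theta\wedge\eta]=[d\eta]$. One has $H''/\partial_t^{-1}H''=(\calO/\Jac)\,\omega$.

The module $\calG$ carries a decreasing filtration $V$, indexed so that $\partial_tt-\beta$ is nilpotent on $\mathrm{gr}_V^\beta\calG$. The operators $t$ and $\partial_t^{-1}$ raise the index by one. A nonzero eigenvector of $\partial_tt$ with eigenvalue $\beta$ lies in $V^\beta\calG$ and not in $V^{>\beta}\calG$. We let $V^\beta\calO\supset\Jac$ be the ideals defined by the induced filtration on $\calO/\Jac$. The \emph{minimal exponent} $\alpha_x$ is the largest $\beta$ with $H''\subset V^\beta\calG$, or equivalently with $V^\beta\calO=\calO$. We will use the following properties.
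\begin{itemize}
\item[(1)] $\alpha_x>1$. Indeed, $\Theta$ has rational singularities \cite{el}, and this is equivalent to $\alpha_x>1$ \cite{saito1}.
\item[(2)] $\fm\cdot V^\beta\calO\subset V^{>\beta}\calO$ (see \cite[\S1]{jksy}).
\item[(3)] $V^2\calO$ is the stalk of the Hodge ideal $I_1(\Theta)$ of \cite{mp}. In general the two agree modulo $(\theta)+\Jac$ \cite{saito2}, and by (1) both contain this ideal.
\item[(4)] A singular point of type $A_k$ has $\alpha_x=\frac{g-1}2+\frac1{k+1}>2$.
\end{itemize}

\begin{lem}\label{lembri}
Let $\xi$ be a germ of vector field at $x$ satisfying \eqref{cof}. If its cofactor $b$ lies in $V^{>2}\calO$, then $b\in\Jac$.
\end{lem}
\begin{proof}
For $\eta=\iota_\xi\omega$ we have $d\theta\wedge\eta=\theta b\,\omega$ and $d\eta=2b\,\omega$. Hence $\partial_tt[b\omega]=2[b\omega]$. By (1), $\partial_t^{-1}H''\subset V^{>2}\calG$, so the hypothesis gives $[b\omega]\in V^{>2}\calG$. Therefore $[b\omega]=0$, and in particular $b\in\Jac$.
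\end{proof}

The next lemma is implicit in Musta\c t\u a--Popa \cite[\S29]{mp}; see also \cite{mengp}. We recall the argument.

\begin{lem}\label{lemmp}
At most one point $x\in\Theta$ has $\alpha_x<2$. Such a point satisfies $2x=0$, and $V^2\calO=\fm$ there.
\end{lem}
\begin{proof}
Let $Z$ be the finite scheme defined by $I_1(\Theta)$. By \cite[Thm. 28.2]{mp},
$$
H^1(A,I_1(\Theta)\otimes\calO_A(2\Theta)\otimes P)=0\qquad\text{for all }P\in\mathrm{Pic}^0(A).
$$
Thus the Kummer map embeds every translate of $Z$. But every subscheme of length two has a translate that the Kummer map sends to a reduced point. So $Z$ has length at most one. Since $Z=-Z$, the lemma follows from (3).
\end{proof}

\subsection{Angular momentum}
Let $S$ be a stress tensor, and center the coordinates at $x$. Because $S$ is symmetric, the vector field $z_j\xi^i-z_i\xi^j$ again satisfies \eqref{cof}, with cofactor $z_jb^i-z_ib^j$. Lemma \ref{lembri} gives the implication
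\begin{equation}\label{ang}
z_jb^i-z_ib^j\in V^{>2}\calO\quad\Longrightarrow\quad z_jb^i-z_ib^j\in\Jac .
\end{equation}

\begin{lem}\label{lemgood}
If $\alpha_x\ge2$, then every $b^i$ lies in $\Jac$ at $x$.
\end{lem}
\begin{proof}
By (2) we have $\fm\subset V^{>2}\calO$. Suppose that $b^1\notin\Jac$. Lemma \ref{lembri} then shows that $b^1$ is a unit and that $\alpha_x=2$. By \eqref{ang}, $z_jb^1\equiv z_1b^j$ modulo $\Jac$ for all $j$, so $\fm=(z_1)+\Jac$. Thus the Hessian of $\theta$ has corank at most one, and the singularity is of type $A_k$. This contradicts (4).
\end{proof}

Assume now that $S$ is nontrivial. By Proposition \ref{proloc} and Lemma \ref{lemgood}, there is a point with $\alpha_x<2$. By Lemma \ref{lemmp} it is unique, and after a translation we may take it to be the origin, keeping $\Theta$ symmetric. The entries of $S$ are even and vanish at the origin, and the cofactors are odd. By (2), $\fm^2\subset V^{>2}\calO$. Combining Lemma \ref{lembri}, Lemma \ref{lemgood} and Proposition \ref{proloc}, we obtain for every $y\in\bC^g$
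\begin{equation}\label{crit}
\sum_i y_ib^i\in\Jac+\fm^2\ \text{ at the origin}\quad\Longrightarrow\quad\sum_i y_i\xi^i\ \text{ is trivial}.
\end{equation}
We write $\ell^i$ for the linear part of $b^i$.

\begin{pro}\label{protriple}
If $S$ is nontrivial, then $\Theta$ has multiplicity at least three at the origin.
\end{pro}
\begin{proof}
Otherwise $\theta$ is even, and in suitable linear coordinates $\theta=q+O(|z|^4)$ with $q=z_1^2+\dots+z_r^2$ and $r\ge1$. By (4) we have $r<g$. Note that $\Jac+\fm^3=(z_1,\dots,z_r)+\fm^3$.

Let $k\le r$. Since $z_gb^k-z_kb^g\in\fm^2$, this function lies in $\Jac$ by \eqref{ang}. Hence $z_g\ell^k\in(z_1,\dots,z_r)$, so $\ell^k$ is a combination of $z_1,\dots,z_r$. By \eqref{crit} the row $\xi^k$ is trivial.

By symmetry, $S^{ik}\in\calH_2$ for all $i$ and all $k\le r$. The quadratic parts $Q^{ik}$ of these entries are combinations of the forms $qq_{jl}-q_jq_l$, so they involve only $z_1,\dots,z_r$. The cubic terms of \eqref{cof} read
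$$
\sum_{k\le r}Q^{ik}q_k=\ell^iq .
$$
Thus every $\ell^i$ involves only $z_1,\dots,z_r$. By \eqref{crit} all rows of $S$ are trivial, a contradiction.
\end{proof}

\begin{pro}\label{promult}
If $S$ is nondegenerate, then $\Theta$ has multiplicity $(g+1)/2$ at the origin, and some entry of $S$ has order two.
\end{pro}
\begin{proof}
By \eqref{crit} the forms $\ell^1,\dots,\ell^g$ are linearly independent. This gives the second assertion, and shows that the $b^i$ generate $\fm$. Since $b^i\theta\in\Jac$, the class of $\theta$ lies in the socle of $\calO/\Jac$.

Let $m\ge3$ be the multiplicity, and write $\theta_j=\sum_kM_{jk}z_k$ with $M_{jk}\in\fm^{m-2}$. The socle is generated by $\Delta=\det M$ \cite{scheja}. Hence
\begin{equation}\label{euler}
\theta=\mathcal E(\theta)+c\,\Delta
\end{equation}
for a germ of vector field $\mathcal E$ and a constant $c$. By Cramer's rule, $b^i\Delta=\zeta^i(\theta)$ for vector fields $\zeta^i$ of order at least $g-1\ge4$. Multiplying \eqref{euler} by $b^i$, we see that
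$$
\xi^i-b^i\mathcal E-c\,\zeta^i
$$
kills $\theta$, and so is a Koszul field. The components of a Koszul field lie in $\Jac\subset\fm^2$. So does its divergence $\sum_{j,k}\theta_k\,\partial A^{jk}/\partial z_j$.

As $\xi^i$ has order at least two, it follows first that $\mathcal E$ vanishes at the origin. Let $\mathcal E_1$ be its linear part. Comparing the linear parts of the divergences, we then get
$$
2\ell^i=\mathcal E_1(\ell^i)+\operatorname{tr}(\mathcal E_1)\,\ell^i\qquad(1\le i\le g).
$$
The $\ell^i$ form a basis of $T^*$. So $\mathcal E_1=\lambda\sum_j z_j\partial/\partial z_j$ with $(g+1)\lambda=2$. Finally, $\Delta$ has order at least $g(m-2)>m$, and the terms of degree $m$ in \eqref{euler} give $m\lambda=1$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
We use the triple point criterion in the following form.

\begin{teo}[\cite{cmf,casa}]\label{teocm}
An indecomposable ppav of dimension five whose theta divisor has a point of multiplicity at least three is either a hyperelliptic Jacobian or the intermediate Jacobian of a smooth cubic threefold.
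\end{teo}

\begin{proof}[Proof of Theorem \ref{main1}]
By Propositions \ref{proex} and \ref{projet}, the theta function of an intermediate Jacobian satisfies a nondegenerate system \eqref{pde}.

Conversely, let $G$ be nondegenerate, and put $S=\theta^2G$. Proposition \ref{promult} gives a point of multiplicity $m=(g+1)/2$ at which some entry of $S$ has order two. Every element of $\calH_4$ has order at least $2m-4=g-3$ there. Hence $g=5$.

If $g=5$ and $G$ is nontrivial, Proposition \ref{protriple} gives a point of multiplicity at least three, and Theorem \ref{teocm} applies. The hyperelliptic case does not occur, since there the theta divisor is singular along a surface.
\end{proof}

\section{The closure of the intermediate Jacobian locus}\label{secclos}
By Theorem \ref{teocm} and Collino's theorem \cite{col}, the indecomposable ppavs in $(\bar I\cap\calA_5)\setminus I$ are exactly the hyperelliptic Jacobians (cf. \cite[Thm. 1.1]{cml}). It remains to see that the normalized stress tensor survives in these limits.

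\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that $S=\theta^2G$ has the stated expansion. Let $f$ be the leading term of $\theta$ at the given point, and $m$ its degree. The lowest terms of \eqref{cof} are
$$
m\,z_if=\tfrac{g+1}2\,z_if,
$$
so $g=2m-1$. As before, $S^{ij}\in\calH_4$ forces $2m-4\le2$. Since $g\ge4$, we get $g=5$ and $m=3$. Hence $(A,\Theta)\in\bar I$.

Conversely, the points of $I$ are covered by Propositions \ref{proex} and \ref{projet}. So let $(A_t,\Theta_t)$ be a family over a disc, with $A_0$ hyperelliptic and $A_t\in I$ for $t\neq0$. After a base change we may assume that every $\theta_t$ is odd and has order three.

By Lemma \ref{lemhir} i), we can choose a symmetric matrix $S_t$ of second order theta functions, holomorphic in $t$, whose entries have $2$-jets $z_iz_j$. It can be corrected to a stress tensor with the same $2$-jets exactly when the vector $\theta_t^3\dv(S_t/\theta_t^2)$ lies in the image of
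$$
\Sym^2T\otimes\calH_2\longrightarrow T\otimes H^0(A_t,3\Theta_t),\qquad R\mapsto\theta_t^3\dv(R/\theta_t^2).
$$
Since the $u_{jkl}$ are independent on every fiber, this map has constant rank. The condition is therefore closed in $t$. It holds for $t\ne0$, and so also for $t=0$.

Lastly we check that the entries of the resulting stress tensor on $A_0$ lie in $\calH_4$. By Kempf's theorem \cite{kempf}, the tangent cone to $\Theta_0$ at its triple point is given by the determinant of the generic $3\times3$ Hankel matrix. At a matrix of rank two, the gradient of this determinant is proportional to the square of the binary quadratic form spanning the kernel. These squares sweep out a projected Veronese surface in $\bP^4$, which lies on no quadric. Thus Lemma \ref{lemhir} ii) applies.
\end{proof}

\end{document}
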